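\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cX}{\mathcal X}\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\ff}{\mathfrak f}
\newcommand{\bT}{\mathbf T}\newcommand{\bV}{\mathbf V}\newcommand{\bW}{\mathbf W}
\newcommand{\bt}{\mathbf t}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Nm}{Nm}
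\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Elliptic curves of stable rank one over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field in which some rational prime has only one prime divisor. Examples are all $S_n$-fields, all fields of prime degree, and all pure fields $\Q(\sqrt[n]d)$ with $d>1$ squarefree. We show that there are infinitely many elliptic curves $E/\Q$ with $E(K)=E(\Q)\simeq\Z$. For an arbitrary number field $K$, we show that such curves exist as soon as one semistable curve has the root numbers that this equality predicts. The results are unconditional, and they answer a question of Poonen for these fields.

The proofs combine Heegner points and a $2$-parity theorem for Artin twists with a ``norm trick'', which uses quadratic twists defined over $\Q$ to shrink $2^\infty$-Selmer groups over an arbitrary Galois extension.
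\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. An elliptic curve $E/\Q$ has \emph{stable rank} in $K$ if $\rk E(K)=\rk E(\Q)$. Curves of stable positive rank have been sought since Denef \cite{Den} used them to transfer the undecidability of Hilbert's tenth problem from $\Z$ to larger rings. Poonen \cite{Poo} showed that a curve of stable rank one makes $\Z$ diophantine in $\cO_K$, and asked whether every $K$ admits such a curve.

Most work on rank stability fixes the curve and varies the field \cite{MR18,GFP,KN,FN}. For example, Shnidman and Weiss \cite{SW} show that many curves with a point of order $3$ have new rank zero over a positive proportion of the fields $\Q(\sqrt[6]d)$. Much less is known when the field is given first. Mazur and Rubin \cite{MR10} treated cyclic extensions of prime degree, assuming the finiteness of Tate--Shafarevich groups. Zywina \cite{Zyw} treated quadratic extensions unconditionally, following work of Koymans--Pagano \cite{KP} and Alp\"oge--Bhargava--Ho--Shnidman \cite{ABHS}. These results allow any base field, so they can be applied one step at a time in a tower. However, the curve changes at each step, and they do not produce a curve over $\Q$ whose rank is stable in a given non-solvable field.

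In this paper, we construct such curves for fields of every degree.

\subsection{Rank stability}

\begin{theorem}\label{thm:main}
Let $K$ be a number field, and suppose that there is a rational prime with exactly one prime of $K$ above it. Then there are elliptic curves $E/\Q$, with infinitely many distinct $j$-invariants, such that
\[E(K)=E(\Q)\simeq\Z\]
and the $2$-primary part of the Tate--Shafarevich group of $E/K$ is finite.
\end{theorem}

By Chebotarev's theorem, the hypothesis holds if $K$ has degree $n$ and its Galois group contains an $n$-cycle. This covers all $S_n$-fields, all fields of prime degree, and all cyclic fields. It also holds if some prime is totally ramified. This covers all fields defined by Eisenstein polynomials, and all fields $\Q(\sqrt[n]d)$ such that some prime divides $d$ to a power coprime to $n$.

Some hypothesis is needed. Every elliptic curve over $\Q$ has root number $+1$ over $\Q(\sqrt{-1},\sqrt{17})$, and so should have even rank there \cite{DD11}. In general, the parity conjecture says that for a self-dual representation $\rho$ of a Galois group $\Gal(L/\Q)$, the root number $w(E,\rho)$ gives the parity of the multiplicity of $\rho$ in $E(L)$. Our second result says that it suffices for one semistable curve to pass the resulting test.

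\begin{theorem}\label{thm:root}
Let $K$ be any number field. Suppose that there is a semistable elliptic curve $E_0/\Q$ such that $w(E_0)=-1$, and $w(E_0,\rho)=1$ for every non-trivial irreducible orthogonal constituent $\rho$ of $\Ind_K^\Q\one$. Then the conclusion of Theorem \ref{thm:main} holds for $K$.
\end{theorem}

Both theorems follow from a statement about an arbitrary finite Galois extension $L/\Q$, with group $G$. Write $T=T_2E$ and $V=T\otimes\Q_2$, and let
\[X(E/L)=H^1_f(L,V)=\Q_2\otimes_{\Z_2}\varprojlim_j\Sel_{2^j}(E/L).\]
This representation of $G$ contains $E(L)\otimes\Q_2$, and its dimension is the corank of $\Sel_{2^\infty}(E/L)$. We identify complex representations of $G$ with representations over $\overline\Q_2$. A \emph{sign datum} is a finite set $P$ of primes, together with a character $\epsilon_p\colon G_{\Q_p}\to\{\pm1\}$ for each $p\in P$. For a representation $\rho$ of $G$, put
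\[\theta(\rho)=\sum_{p\in P}\dim\Hom_{G_{\Q_p}}(\epsilon_p,\rho).\]

\begin{theorem}\label{thm:general}
Fix $L$ and a sign datum with $\theta(\one)$ odd, and let $\alpha=2/(3|G|)$. There are elliptic curves $E/\Q$, with infinitely many distinct $j$-invariants, which have the following property. For $\gg_E H/(\log H)^{1-\alpha}$ squarefree integers $0<d\le H$, the quadratic twist $E_d$ satisfies:
\begin{enumerate}
\item $\rk E_d(\Q)=1$, and $E_d(L)$ is torsion-free;
\item $X(E_d/L)\otimes\overline\Q_2\simeq\bigoplus\rho$, where the sum is over the irreducible orthogonal representations $\rho$ of $G$ with $\theta(\rho)$ odd, each taken once.
\end{enumerate}
\end{theorem}

We do not show that every number field admits a curve of stable \emph{positive} rank. When root numbers exclude stable odd rank, one needs rank at least two over $\Q$, and our method does not produce such curves. Nor do we prove Theorem \ref{thm:root} for curves $E_0$ with arbitrary additive reduction.

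\subsection{The norm trick}

We twist only by primes whose Frobenius acts on $E[2]$ with order $3$. As in \cite{MR10}, such twists leave the $2$-Selmer group unchanged. Heegner points over genus fields then define a $2$-adic measure on the family of twists, in the spirit of the horizontal $p$-adic $L$-functions of Kriz--Nordentoft \cite{KN}. Wherever this measure is non-zero, the twist has a point of infinite order. It remains to make $X(E_d/L)$ small while keeping the measure non-zero.

For this we use Smith's idea \cite{Smi17,Smi22} of comparing higher Cassels--Tate pairings at the vertices of a $k$-dimensional cube of twists, where their alternating sum is governed by iterated commutators. The case $k=1$, with primes as above, also appears in \cite{Mor}. Smith's theorems impose conditions on the residual representation, which the twists $V\otimes\rho$ need not satisfy. Over $L$, the difficulty takes a simple form. A twist that comes from $\Q$ changes the pairing by a sum of $|G|$ conjugate terms, and this sum can vanish modulo $2$, which is the only precision that the commutators control.

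The trick is to take $k$ characters of $G_L$ and to use the cube of dimension $k|G|$ spanned by all their conjugates. Its top vertex is a norm, so it comes from $\Q$. The pairing at that vertex is a sum over subsets $I\subset G\times\{1,\dots,k\}$, in which the term for $I$ is divisible by $2^{|I|}$. We arrange that only subsets meeting all $k$ copies of $G$ contribute. If such a subset has a non-trivial stabilizer, then it has at least $2k$ elements, and is negligible. So the sum is $|G|$ times a sum over orbits, and information modulo $2$ suffices to show that the latter is non-zero.

This reduces every multiplicity in $X(E_d/L)$ to $0$ or $1$, and we must then compute parities. We choose $E$ with square discriminant and $E(L)[2]=0$. Then $E[2]$ is irreducible over $\F_2$, which provides the twisting primes. It is reducible over $\F_4$, which lets us compute parities as if $E$ had an isogeny. The analogous computation for isogenies of odd degree is in \cite{CFKS}; ours uses quadratic forms on local cohomology, as in \cite{PR,KMR}.

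Interpolation over families of quadratic twists also underlies the recent $2$-converse theorems \cite{OAI,BT}. We do not use these theorems, and we do not use the finiteness of Tate--Shafarevich groups.

\subsection{Application to Hilbert's tenth problem}

Pasten and Vidaux \cite{PV} show that $\Z$ is diophantine in the \emph{field} $K$ under two hypotheses: the $abc$ conjecture over $K$, and the existence of $E/\Q$ of stable positive rank in $K$. They obtain the second for quadratic fields from \cite{Zyw}. (See also \cite{H10} for further recent work on this problem.)

\begin{corollary}\label{cor:h10}
Let $K$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:root}. Then the $abc$ conjecture over $K$ implies that $\Z$ is diophantine in $K$.
\end{corollary}

For the same fields, \cite{Poo} gives a proof that $\Z$ is diophantine in $\cO_K$ which avoids the additive combinatorics of \cite{KP,ABHS}.

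\subsection{Outline}

In Section \ref{sec:encoding}, we package the Selmer groups of all our twists into one finitely presented module. Section \ref{sec:norm} contains the norm trick, and Section \ref{sec:parity} the parity theorem. In Section \ref{sec:proof}, we construct the curves and their rational points, and prove Theorem \ref{thm:general}. The remaining results are deduced in Section \ref{sec:applications}.

\section{Encoding the twists of $E$}\label{sec:encoding}

The goal of this section is to show that Selmer groups vary polynomially in the families of twists that we use.

\subsection{Measures}

Let $\cX$ be a countable $\F_2$-vector space and let $\Delta=\Hom(\cX,\F_2)$. A \emph{measure for $\cX$} is an element $f$ of the compact local ring $\Z_2[[\Delta]]$. For $\chi\in\cX$, let $f(\chi)\in\Z_2$ be the image of $f$ under $\delta\mapsto(-1)^{\chi(\delta)}$. The class of functions $\chi\mapsto f(\chi)$ is stable under translation, and under pullback by linear maps.

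Given a finite family $(\chi_a)$ in $\cX$ and a set $I$ of indices, let $f_I\in\Z_2$ be the mass that $f$ gives to $\{\delta:\chi_a(\delta)=1\text{ for all }a\in I\}$. Then
\begin{equation}\label{eq:expand}
f\Bigl(\sum_{a\in J}\chi_a\Bigr)=\sum_{I\subset J}(-2)^{|I|}f_I.
\end{equation}
Modulo $2$, the number $f_I$ is multilinear in $(\chi_a)_{a\in I}$. It is the coefficient of $\prod_{a\in I}t_a$ in the image of $f$ under the homomorphism
\begin{equation}\label{eq:dual}
\Z_2[[\Delta]]\to\F_2[(t_a)_a]/(t_a^2)_a,\qquad \delta\mapsto\prod_a(1+\chi_a(\delta)t_a).
\end{equation}

\begin{lemma}\label{lem:dense}
Let $f_1,\dots,f_m$ be measures with $f_j(0)=0$, and let $U$ be the set of $\chi\in\cX$ such that $2^n\mid f_j(\chi)$ for all $j$. Then $U$ meets every coset of some subspace of dimension at most $D=mn2^n$. In particular, if $\cX$ is finite, then $\#U\ge2^{-D}\#\cX$.
\end{lemma}

\begin{proof}
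Identify a finite subspace of $\cX$ with $\{0,1\}^r$. By \eqref{eq:expand}, each $f_j$ agrees on it modulo $2^n$ with an integer polynomial $F_j$ of degree less than $n$. By Lucas' theorem, the indicator function of $U$ is
\[\prod_{j}\prod_{0\le i<n}\Bigl(1+\binom{F_j}{2^i}\Bigr)\pmod2.\]
The product is integer-valued on $\{0,1\}^r$ and has degree at most $D$, so its multilinear expansion has integer coefficients and degree at most $D$. Thus all $(D+1)$-fold differences of $1_U\colon\cX\to\F_2$ vanish. As $0\in U$, there is a non-zero iterated difference of maximal order, and it is the constant function $1$. The span of its directions is the required subspace.
\end{proof}

\subsection{The Cassels--Tate pairing}

We use the pairing of Morgan and Smith. Consider finite Galois modules $M$ over a number field, equipped with local conditions $\mathcal W$. The Cartier dual $M^\vee$ carries the conditions $\mathcal W^\perp$. A short exact sequence
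\[\cE=[0\to M_1\xrightarrow{\iota}M\xrightarrow{\pi}M_2\to0]\]
is \emph{exact with local conditions} if $\iota^{-1}\mathcal W=\mathcal W_1$ and $\pi\mathcal W=\mathcal W_2$.

\begin{theorem}[{\cite[Thm.\ 1.3]{MS1}}]\label{thm:MS}
For such a sequence, there is a bilinear pairing $\CT_\cE\colon\Sel M_2\times\Sel M_1^\vee\to\Q/\Z$ with left kernel $\pi(\Sel M)$. It satisfies $\CT_\cE(x,y)=\CT_{\cE^\vee}(y,x)$. For a morphism $(u_1,u,u_2)\colon\cE\to\cE'$ respecting local conditions, it satisfies $\CT_\cE(x,u_1^\vee y)=\CT_{\cE'}(u_2x,y)$.
\end{theorem}

The pairing is computed as follows \cite[Def.\ 3.2]{MS1}. Represent $x$ and $y$ by cocycles. Lift $x$ to a cochain $\hat x$ with values in $M$, and choose a $2$-cochain $\varepsilon$ with $d\varepsilon=d\hat x\cup y$. At each place $v$, lift $x$ to a local cocycle $\tilde x_v$ satisfying the local condition. Then
\begin{equation}\label{eq:CT}
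\CT_\cE(x,y)=\sum_v\inv_v\bigl((\hat x-\tilde x_v)\cup y-\varepsilon\bigr).
\end{equation}
The result does not depend on the choice of decomposition groups \cite[\S3]{MS2}.

\subsection{Selmer groups with coefficients}\label{subsec:setup}

Let $L/\Q$ be a finite Galois extension with group $G$. Let $E/\Q$ be an elliptic curve without complex multiplication, such that $E(L)[2]=0$. Then some element of $G_L$ acts on $E[2]$ with order $3$. Fix a finite set $S$ of places of $\Q$ containing $2$, $\infty$, the bad primes of $E$, and the primes ramified in $L$.

\begin{definition}
Let $F$ be $\Q$ or $L$. A prime of $F$ not above $S$ is \emph{silent} if its Frobenius acts on $E[2]$ with order $3$. Let $\cX_F$ be the group of characters $G_F\to\F_2$ that vanish on all decomposition groups above $S$ and ramify only at silent primes.
\end{definition}

We write $E^\chi$ for the quadratic twist by $\chi$. The group $G$ acts on $\cX_L$, and we put $\Nm\eta=\sum_{g\in G}g\eta$. Corestriction gives a map $\cores\colon\cX_L\to\cX_\Q$, and $\cores\eta$ restricts to $\Nm\eta$.

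Let $R=\Z_2[[\Delta]]$ be the ring of measures for $\cX_L$, with maximal ideal $\mathfrak m$. Let $N$ be a $\Z_2$-lattice with a $G_L$-action, such that $N\otimes\Q_2\simeq V^{r}$ for some $r\ge1$. For a finite discrete $R$-module $A$, let $G_L$ act diagonally on $N\otimes A$, using the tautological map $G_L\to\Delta\subset R^\times$. Every composition factor of $N\otimes A$ is $E[2]$. Hence $H^0(L,N\otimes A)=0$, and all local cohomology of $N\otimes A$ vanishes at silent primes.

For $v$ above $S$, let $H^1_f(L_v,N)$ be the preimage of $H^1_f(L_v,V)^r$ in $H^1(L_v,N)$. As the local condition on $N\otimes A$ at $v$, we take the image of $H^1_f(L_v,N)\otimes A$. At all other places we take the unramified condition. Let $\Sel(A)\subset H^1(L,N\otimes A)$ be the resulting Selmer group.

\begin{lemma}\label{lem:exact}
The functor $A\mapsto N\otimes A$ sends short exact sequences to sequences that are exact with local conditions.
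\end{lemma}

\begin{proof}
There is nothing to check at silent primes. At the other primes outside $S$ the modules are unramified, and the claim is standard. Let $v$ lie above $S$, so that $G_{L_v}$ acts trivially on $A$. Surjections clearly induce surjections of local conditions. By the universal coefficient theorem, the quotient of $H^1(L_v,N\otimes A)$ by the local condition is naturally an extension of $\mathrm{Tor}_1(H^2(L_v,N),A)$ by $(H^1(L_v,N)/H^1_f(L_v,N))\otimes A$. Both functors preserve injections, since $H^1/H^1_f$ is torsion-free. This gives $\iota^{-1}\mathcal W=\mathcal W_1$.
\end{proof}

\begin{proposition}\label{prop:Y}
There is a finitely presented $R$-module $Y$ with $\Sel(A)=\Hom_R(Y,A)$, naturally in $A$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:exact} and the vanishing of $H^0$, the $R$-linear functor $\Sel$ is left exact. It is therefore represented by the Pontryagin dual $Y$ of $\varinjlim\Sel(\Hom(R/\mathfrak a,\Q/\Z))$, where $\mathfrak a$ runs over open ideals. Since $\Sel(\F_2)$ is finite, Nakayama's lemma gives $Y=R^n/\mathcal R$ with $\mathcal R\subset\mathfrak mR^n$. By Nakayama's lemma again, it is enough to bound $s$ whenever there is a continuous $R$-linear surjection $\mathcal R\to\F_2^s$.

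Let $\mathcal R'$ be its kernel, and choose an open ideal $\mathfrak a$ with $\mathfrak aR^n\cap\mathcal R\subset\mathcal R'$. We obtain an exact sequence
\[0\to\F_2^s\to R^n/(\mathcal R'+\mathfrak aR^n)\to Y/\mathfrak aY\to0.\]
Let $x\in\Sel(Y/\mathfrak aY)$ be the projection. For $\lambda\colon\F_2^s\to\F_2$, push this sequence out along $\lambda$ and tensor with $N$. Pairing with $x$ gives a functional on $\Sel((N/2)^\vee)$, which is linear in $\lambda$ by naturality. If $s>\dim\Sel((N/2)^\vee)$, it vanishes for some $\lambda\ne0$. Then $x$ lifts to a map from $Y$ to the pushout. Comparing with the given map from $R^n$, we obtain a homomorphism $R^n\to\F_2$ that is non-zero on $\mathcal R$. This contradicts $\mathcal R\subset\mathfrak mR^n$.
\end{proof}

Fix a presentation matrix $(a_{ij})$ for $Y$, and let $\ff_N$ be the ideal generated by the elements $a_{ij}-a_{ij}(0)$. For $\chi\in\cX_L$, let $Y_\chi$ be the cokernel of $(a_{ij}(\chi))$, and let $\Z/2^j(\chi)$ denote $\Z/2^j$ with $R$ acting through $\chi$. Then
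\[\Hom(Y_\chi,\Z_2)=\varprojlim_j\Sel(\Z/2^j(\chi))\]
has rank $r\dim X(E^\chi/L)$. Choose $e$ such that $2^e$ kills the torsion subgroup of $Y_0$. For an ideal $\ff$, we write $2^k\mid\ff(\chi)$ if $2^k\mid f(\chi)$ for all $f\in\ff$.

\begin{lemma}\label{lem:semi}
Suppose that $k>e$ and $2^k\mid\ff_N(\chi)$. Then $\dim X(E^\chi/L)\le\dim X(E/L)$. If equality holds, then every element of $2^e\Sel(\Z/2^k(\chi))$ lifts to $\Sel(\Z/2^{2k}(\chi))$.
\end{lemma}

\begin{proof}
We have $Y_\chi/2^k\simeq Y_0/2^k$, and this group has exactly $\rk Y_0$ cyclic factors of order $2^k$. So $\rk Y_\chi\le\rk Y_0$. If equality holds, then $Y_\chi\simeq Y_0$. In that case, $2^e$ times any homomorphism $Y_\chi\to\Z/2^k$ kills the torsion subgroup, and so lifts to $\Z_2$.
\end{proof}

\section{Shrinking Selmer groups and the norm trick}\label{sec:norm}

We keep the set-up of Section \ref{subsec:setup}. The following is the main result of this section.

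\begin{theorem}\label{thm:shrink}
Let $h$ be a measure for $\cX_\Q$ with $h(0)\ne0$. Then there exists $\chi\in\cX_\Q$ such that $h(\chi)\ne0$ and $\bigl(\bigwedge^2X(E^\chi/L)\bigr)^G=0$.
\end{theorem}

Among the $\chi$ with $h(\chi)\neq0$, choose one that minimizes $\dim X(E^\chi/L)$. Replace $E$ by $E^\chi$, add the primes ramified in $\chi$ to $S$, and translate and restrict $h$. Writing $X=X(E/L)$, we may therefore assume that
\begin{equation}\label{eq:minimal}
\dim X(E^\chi/L)\ge\dim X\quad\text{for all }\chi\in\cX_\Q\text{ with }h(\chi)\ne0.
\end{equation}
For the rest of the section, we suppose that there is a non-zero $\beta\in(\bigwedge^2X)^G$, and we derive a contradiction.

\subsection{An auxiliary lattice}

Choose $\omega\in G_L$ acting on $T$ with order $3$. Then $\omega^2+\omega+1=0$ on $V$, so $\omega-1$ is invertible on every $G_L$-stable $\Z_2$-submodule of a power of $V$. It is also invertible on each $N\otimes A$. Every class in the first cohomology of one of these modules thus has a unique representative that vanishes at $\omega$. We call this cocycle \emph{normalized}.

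The group $G_\Q$ acts on $X^*\otimes V$. The inclusion $X\subset H^1(L,V)$ defines a $G$-invariant class $z\in H^1_f(L,X^*\otimes V)$, which we identify with its normalized cocycle.

\begin{lemma}\label{lem:lattice}
There are a $G_\Q$-lattice $N$ as in Section \ref{subsec:setup}, containing the values of $z$, and a $G_L$-equivariant bilinear form $B\colon N\times N\to\Z_2(1)$, such that:
\begin{enumerate}
\item $z\in H^1_f(L,N)^G$;
\item the symmetric form $b(n,n')=B(n,n')+B(n',n)$ is $G_\Q$-equivariant;
\item $b(z(\sigma),z(\tau))\not\equiv0\pmod2$ for some $\sigma,\tau\in G_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_1$ be the $\Z_2$-span of $z(G_L)$. It is $G_L$-stable by the cocycle relation. By the uniqueness of normalized cocycles, it is the smallest finitely generated $G_L$-submodule from whose cohomology the class $z$ comes. Since this class is $G$-invariant, $N_1$ is $G_\Q$-stable. As $E$ has no complex multiplication, $V$ is absolutely irreducible over $L$. So $N_1$ spans $(X/X')^*\otimes V$ for some subspace $X'$. The classes in $X'$ are then zero, and hence $N_1$ spans $X^*\otimes V$.

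The product of $\beta$ and the Weil pairing is a non-zero, symmetric, $G_\Q$-equivariant form on $X^*\otimes V$. Scale it so that its values on $N_1$ generate $\Z_2(1)$. Let $N=N_1\otimes\Z_2[\zeta_3]$, with trivial Galois action on the second factor. Extend the form $\Z_2[\zeta_3]$-bilinearly, and compose it with a $\Z_2$-linear retraction $\Z_2[\zeta_3]\to\Z_2$ to obtain $b$. Then (3) holds, and (1) holds because $H^1(L,N)$ is torsion-free.

It remains to find $B$. Let $e_1,e_2\in V\otimes\Q_2(\zeta_3)$ be eigenvectors of $\omega$. Then $N=(\Lambda_1\otimes e_1)\oplus(\Lambda_2\otimes e_2)$ for two lattices $\Lambda_1,\Lambda_2$ in $X^*\otimes\Q_2(\zeta_3)$. By the theory of elementary divisors, there is a decomposition of this space into lines $\ell_i$ that splits both lattices. So $N$ is the direct sum of the $G_L$-modules $N^{(i)}=N\cap(\ell_i\otimes V)$. Since $\beta$ is alternating, $b$ vanishes on each $N^{(i)}\times N^{(i)}$. We may take $B(\sum n_i,\sum n'_j)=\sum_{i<j}b(n_i,n'_j)$.
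\end{proof}

From now on, $\Sel$, $Y$ and $e$ refer to this lattice $N$.

\subsection{A universal Cassels--Tate pairing}

View $z$ as a homomorphism $Y_0\to\Z_2$. The presentation of $Y$ is constant modulo $\ff_N$, so $z$ lifts to a class $\tilde z\in\Sel(R/\ff_N)$. Fix a lift to $G_\Q$ of each $g\in G$. By transport of structure, we obtain $g\tilde z\in\Sel(R/g\ff_N)$, which also lifts $z$. The values of $\tilde z$ and $g\tilde z$ on the generators of $Y$ therefore differ by finitely many elements of the augmentation ideal. Hence we can choose a finitely generated $G$-stable ideal $\ff$, contained in the augmentation ideal, such that:
\begin{itemize}
\item $\ff$ contains $\ff_N$ and the measure $\eta\mapsto h(\cores\eta)-h(0)$;
\item $g\tilde z=\tilde z$ in $\Sel(R/\ff)$ for all $g\in G$.
\end{itemize}

Let $A$ be a finite discrete $R$-algebra, and let $J$ be an ideal with $\ff A\subset J$ and $J^2=0$. Let $x\in\Sel(A/J)$ be the image of $\tilde z$, and let
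\[\cE=[0\to N\otimes J\to N\otimes A\to N\otimes A/J\to0].\]
Let $C\colon N\times N\to\Z_2(1)$ be any $G_L$-equivariant bilinear form. For $\lambda\colon J\to\Q_2/\Z_2$, define
\[C_\lambda\colon N\otimes A/J\to(N\otimes J)^\vee,\qquad C_\lambda(n'\otimes a)(n\otimes j)=\lambda(aj)C(n,n').\]
This map is equivariant, because $\Delta$ has exponent $2$. It respects local conditions, because $H^1_f(L_v,V)$ is isotropic and $H^2(L_v,\Z_2(1))$ is torsion-free. Define $\Phi_C(A,J)\in J$ by
\[\lambda(\Phi_C(A,J))=\CT_\cE(x,C_\lambda x)\quad\text{for all }\lambda.\]
By Theorem \ref{thm:MS}, this element is functorial in $(A,J)$. Taking the limit over the finite quotients of $R/\ff^2$, we obtain an element of $\ff/\ff^2$. In particular, there is a measure $\Phi\in\ff$ whose image in every such $A$ is $\Phi_B(A,J)$.

\begin{lemma}\label{lem:Phi}
Suppose that $k>e$, and that $\chi\in\cX_L$ satisfies $2^k\mid\ff(\chi)$.
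\begin{enumerate}
\item We have $\Phi(g\chi)\equiv\Phi(\chi)\pmod{2^{2k-1}}$ for all $g\in G$.
\item If $\dim X(E^\chi/L)\ge\dim X$, then $\Phi(\chi)\equiv0\pmod{2^{2k-e}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\Phi_C=\Phi_{C'}$, where $C'$ is the transpose of $C$. Extend $\lambda$ to $A$. The formula for $C_\lambda$ then defines a map $N\otimes A\to(N\otimes A)^\vee$. Since $J^2=0$, this is a morphism $u\colon\cE\to\cE^\vee$, with $u_2=C_\lambda$ and $u_1^\vee=C'_\lambda$. By Theorem \ref{thm:MS},
\[\CT_\cE(x,C'_\lambda x)=\CT_{\cE^\vee}(C_\lambda x,x)=\CT_\cE(x,C_\lambda x).\]
It follows that $\Phi_b=2\Phi_B$.

Now take $A=\Z/2^{2k}(\chi)$ and $J=2^kA$. Conjugation by $g$ carries the pair $(\cE,x)$ for $\chi$ to the pair for $g\chi$. It preserves $b$ and the local invariant maps. So $2\Phi(g\chi)\equiv2\Phi(\chi)\pmod{2^{2k}}$, which is (1). In case (2), Lemma \ref{lem:semi} shows that $2^ex$ lies in the left kernel of $\CT_\cE$, so $2^e\Phi(\chi)\equiv0\pmod{2^{2k}}$.
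\end{proof}

\subsection{The top coefficient}

Write $[k]=\{1,\dots,k\}$. Let $\bar z$ be the reduction of the cocycle $z$ modulo $2$. Let $\Gamma$ be the group of $\sigma\in G_L$ that act trivially on $N/2$ and satisfy $\bar z(\sigma)=0$. Its fixed field is a finite extension of $L$, unramified outside $S$.

\begin{proposition}\label{prop:top}
Let $k\ge2$, and let $\chi_1,\dots,\chi_{k-1}\in\cX_L$ have linearly independent restrictions to $\Gamma$. Suppose that $f_I$ is even for all $f\in\ff$ and all $I\subset[k-1]$. Then there exists $\chi_k\in\cX_L$ such that $\Phi_{[k]}$ is odd.
\end{proposition}

\begin{proof}
Let $A'=\F_2[t_1,\dots,t_{k-1}]/(t_i^2)$, viewed as an $R$-algebra by \eqref{eq:dual}. By hypothesis, $\ff A'=0$. Put $\cM=N\otimes A'$ and $\bt=t_1\cdots t_{k-1}$, and let $x\colon G_L\to\cM$ be the normalized cocycle representing $\tilde z$. It reduces to $\bar z$ modulo the $t_i$.

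Extend $B$ to an $A'$-bilinear form on $\cM$, and let $\langle m,m'\rangle\in\F_2$ be the coefficient of $\bt$ in $B(m,m')$. As $x$ satisfies the local conditions, $x\cup x\in H^2(L,\mu_2)$ is everywhere locally trivial, and hence trivial. So there is a continuous function $\gamma\colon G_L\to\F_2$ with
\begin{equation}\label{eq:gamma}
\gamma(\sigma\tau)=\gamma(\sigma)+\gamma(\tau)+\langle x(\sigma),\sigma x(\tau)\rangle.
\end{equation}

\emph{Step 1. There is an element $\xi$ of the closed commutator subgroup of $G_L$ that acts trivially on $\cM$ and satisfies $x(\xi)=0$ and $\gamma(\xi)=1$.}

Let $Z$ be the set of $\sigma$ in the closed commutator subgroup that act trivially on $\cM$ and satisfy $x(\sigma)\in\bt\cM$. Write $x(\sigma)=\bt\,n(\sigma)$. Then $Z$ is a normal subgroup of $G_L$, and $n\colon Z\to N/2$ is an equivariant homomorphism.

We claim that $n(Z)$ contains every value of $\bar z$. Choose $s_i\in\Gamma$ with $\chi_j(s_i)=\delta_{ij}$, so that $s_i$ acts on $\cM$ as the scalar $1+t_i$. For any $\sigma\in G_L$, the commutator $[s_i,\sigma]=s_i\sigma s_i^{-1}\sigma^{-1}$ acts trivially on $\cM$, and
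\[x([s_i,\sigma])=t_ix(\sigma)+(\sigma-1)x(s_i).\]
Since $\bar z(s_1)=0$, we have $t_2\cdots t_{k-1}x(s_1)=\bt n_0$ for some $n_0\in N/2$. Hence $[s_{k-1},[\dots,[s_1,\sigma]\dots]]$ lies in $Z$, and its image under $n$ is $\bar z(\sigma)+(\sigma-1)n_0$. Taking $\sigma=\omega$ shows that $n_0\in n(Z)$, and the claim follows.

By \eqref{eq:gamma} and the relation $\bt^2=0$, the restriction of $\gamma$ to $Z$ is a homomorphism. If $\xi$ does not exist, this restriction is $\mu\circ n$ for some linear form $\mu$ on $n(Z)$. For $\sigma\in Z$ and $\tau\in G_L$, apply \eqref{eq:gamma} to both sides of $\tau\sigma=(\tau\sigma\tau^{-1})\tau$. Writing $m=n(\sigma)$, we find that
\[\mu(\tau m)+\mu(m)=B(\bar z(\tau),\tau m)+B(\tau m,\bar z(\tau))=b(\tau m,\bar z(\tau)).\]
Taking $\tau=\omega$ gives $\mu=0$. Therefore $b(n(Z),\bar z(\tau))=0$ for all $\tau$. By the claim, this contradicts Lemma \ref{lem:lattice}(3).

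\emph{Step 2. Construction of $\chi_k$.}

Let $L'/L$ be a finite Galois extension through which $x$, $\gamma$ and the action on $\cM$ factor. Let $S'$ consist of the places of $L$ that lie above $S$ or ramify in $L'$. Choose a modulus supported on $S'$ such that any element congruent to $1$ is a square at every place in $S'$. The elements $\omega$ and $\omega\xi$ have the same image in the corresponding ray class group. By Chebotarev's theorem, there are distinct primes $\mathfrak p,\mathfrak p'\notin S'$ in the same ray class, with Frobenius elements $\omega$ and $\omega\xi$ in $\Gal(L'/L)$ for suitable decomposition groups. Both are silent, since $\xi$ acts trivially on $E[2]$.

Write $\mathfrak p\mathfrak p'^{-1}=(a)$ with $a$ congruent to $1$, and let $\chi_k$ be the character of $L(\sqrt a)/L$. It is trivial at every place of $S'$, and is ramified exactly at $\mathfrak p$ and $\mathfrak p'$. So $\chi_k\in\cX_L$.

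\emph{Step 3. Computation of the pairing.}

Take $A=A'[t_k]/(t_k^2)$ and $J=t_kA$. Identify $\F_2$ with $\frac12\Z/\Z$, and let $\lambda$ be the coefficient of $\bt t_k$. Then $\Phi_{[k]}\bmod2=\CT_\cE(x,B_\lambda x)$. In \eqref{eq:CT}, let $\hat x$ be $x$, viewed in $\cM\oplus t_k\cM$. Then $d\hat x=t_k(\chi_k\cup x)$, so we may take $\varepsilon=\chi_k\cup\gamma$.

At $v\in S'$, we have $\chi_k=0$ and may take $\tilde x_v=\hat x$, so the local term is $0$. At $v\notin S'\cup\{\mathfrak p,\mathfrak p'\}$, we may take $\tilde x_v$ unramified. The local $2$-cocycle is then inflated from $\widehat\Z$, so the local term is again $0$.

At $\mathfrak p$ and $\mathfrak p'$, the cocycle $x$ vanishes on the decomposition group, because $x(\omega)=x(\omega\xi)=0$. We take $\tilde x_v=0$. By \eqref{eq:gamma}, $\gamma$ restricts to an unramified character. Its cup product with the ramified character $\chi_k$ has invariant $\gamma(\mathrm{Frob}_v)$. The total is $\gamma(\omega)+\gamma(\omega\xi)=\gamma(\xi)=1$.
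\end{proof}

\subsection{The norm trick}

Let $\nu=v_2(|G|)$, and fix $k\ge\nu+e+2$ with $k>v_2(h(0))$. For $\eta=(\eta_1,\dots,\eta_k)\in\cX_L^k$ and $J\subset G\times[k]$, put
\[\eta_J=\sum_{(g,i)\in J}g\eta_i.\]
Say that $J$ is \emph{full} if it surjects onto $[k]$. Say that $\eta$ is \emph{good} if $2^{2k}\mid\ff(\eta_J)$ for every $J$ that is not full. Finally, let $D(\eta)\in\F_2$ be the parity of $\Phi_{[k]}$ for the family $(\Nm\eta_1,\dots,\Nm\eta_{k-1},\eta_k)$. The function $D$ is multilinear.

\begin{lemma}\label{lem:good}
There is a good $\eta$ with $D(\eta)=1$.
\end{lemma}

\begin{proof}
First, the map $\eta_1\mapsto(\Nm\eta_1)|_\Gamma$ on $\cX_L$ has infinite rank. Indeed, infinitely many silent rational primes split completely in $L$. Choose one prime of $L$ above each, and form infinitely many disjoint pairs of these whose two members have the same ray class, for a suitable modulus supported above $S$. As in Step 2 above, each pair gives an element of $\cX_L$. Their norms have disjoint non-empty sets of ramified primes outside $S$, so they are independent on $\Gamma$.

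Let $\cX_0\subset\cX_L$ be a finite subspace on which this map has rank $s$. Let $\cX_1$ be a finite subspace containing a character $\chi_k$ as in Proposition \ref{prop:top}, for each tuple in $(\Nm\cX_0)^{k-1}$ to which that proposition applies. Goodness is defined by a number of measures that depends only on $k$, $G$ and $\ff$. So by Lemma \ref{lem:dense}, the good tuples have density at least $c$ in $\cX_0^{k-1}\times\cX_1$, for some $c>0$ independent of $\cX_0$ and $\cX_1$.

The indicator function of the good tuples is a product $\phi_1\cdots\phi_k$. Here $\phi_i$ imposes the conditions for the sets $J$ that miss $G\times\{i\}$, and so does not depend on $\eta_i$. Applying the Cauchy--Schwarz inequality once for each of $\eta_1,\dots,\eta_{k-1}$, and using multilinearity, gives
\[\Bigl|\avg_\eta\phi_1\cdots\phi_k\,(-1)^{D}\Bigr|^{2^{k-1}}\le\avg_{\eta^0,\eta^1\in\cX_0^{k-1}}\ \prod_{w\in\{0,1\}^{k-1}}\phi_k(\eta^w)\ \avg_{\eta_k\in\cX_1}(-1)^{D(\eta^0+\eta^1,\eta_k)},\]
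where $\eta^w=(\eta_1^{w_1},\dots,\eta_{k-1}^{w_{k-1}})$.

Suppose that $\phi_k(\eta^w)=1$ for all $w$. By \eqref{eq:expand} and M\"obius inversion, each family $(\Nm\eta_i^{w_i})_i$ has $2^{2k}\mid2^{|I|}f_I$ for all $f\in\ff$ and $I\subset[k-1]$. So these $f_I$ are even. By multilinearity, they are also even for the family $\chi_i=\Nm(\eta_i^0+\eta_i^1)$. By Proposition \ref{prop:top}, the inner average then vanishes, unless the $\chi_i$ are dependent on $\Gamma$. This happens with probability at most $2^{k-1-s}$.

If $D$ vanished on every good tuple, we would obtain $c^{2^{k-1}}\le2^{k-1-s}$, which is false for large $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrink}]
Take $\eta$ as in Lemma \ref{lem:good}, and apply \eqref{eq:expand} to the family $(g\eta_i)$ indexed by $G\times[k]$. By M\"obius inversion, $2^{|I|}f_I\equiv0\pmod{2^{2k}}$ whenever $f\in\ff$ and $I$ is not full. Full sets have at least $k$ elements, so $2^k\mid\ff(\eta_J)$ for \emph{every} $J$.

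Let $\chi=\sum_i\Nm\eta_i=\eta_{G\times[k]}$. It is the restriction of $\chi'=\cores(\sum_i\eta_i)\in\cX_\Q$. Taking $J=\{1\}\times[k]$, we see that $h(\chi')\equiv h(0)\pmod{2^k}$, so $h(\chi')\ne0$. By \eqref{eq:minimal} and Lemma \ref{lem:Phi}(2),
\begin{equation}\label{eq:lower}
v_2(\Phi(\chi))\ge2k-e.
\end{equation}

On the other hand, $\Phi(\chi)=\sum_Ia_I$, where $a_I=(-2)^{|I|}\Phi_I$. By Lemma \ref{lem:Phi}(1) and M\"obius inversion, $a_{gI}\equiv a_I\pmod{2^{2k-1}}$ for all $g\in G$. If $I$ is not full, then $a_I\equiv0\pmod{2^{2k}}$. If $I$ is full and has a non-trivial stabilizer, then $|I|\ge2k$, and again $a_I\equiv0\pmod{2^{2k}}$. Therefore
\[\Phi(\chi)\equiv|G|\sum_Ia_I\pmod{2^{2k-1}},\]
where $I$ now runs over representatives for the free orbits of full sets.

The terms with $|I|>k$ are divisible by $2^{k+1}$. The orbits with $|I|=k$ are represented by the sets $\{(g_1,1),\dots,(g_{k-1},k-1),(1,k)\}$. By multilinearity, the sum of $\Phi_I$ over these sets is congruent to $D(\eta)=1$ modulo $2$. Since $k+\nu<2k-1$, it follows that $v_2(\Phi(\chi))=k+\nu$. This contradicts \eqref{eq:lower}, because $k>\nu+e$.
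\end{proof}

\section{Parity for curves of square discriminant}\label{sec:parity}

In this section, we compute the parity of
\[m_\rho(E)=\dim(X(E/L)\otimes\rho)^G\]
for a class of curves large enough for our purposes. We assume that $\Q(E[2])$ is a cyclic cubic field not contained in $L$, and we fix a sign datum $(P,(\epsilon_p))$.

\begin{definition}\label{def:adapted}
We say that $E$ is \emph{adapted} to the sign datum if, for some integer $n>v_2(|G|)$, every $p\in P$ satisfies (a), and every other prime $p$ satisfies one of (b)--(d):
\begin{enumerate}
\item[(a)] $E/\Q_p$ is the twist by $\epsilon_p$ of a Tate curve whose parameter is a $2^n$-th power.
\item[(b)] $p=2$, and $E$ has good ordinary reduction $\widetilde E$. The map $E[2^n]\to\widetilde E[2^n]$ has a $G_{\Q_2}$-equivariant section, and $2^n$ kills the $2$-power torsion of $\widetilde E$ over the residue fields of $L$ above $2$.
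\item[(c)] $p$ is odd, $E$ has good reduction, and Frobenius acts on $E[2]$ with order $3$.
\item[(d)] $p$ is odd and unramified in $L$, and $E$ has potentially good reduction.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:parity}
Suppose that $E$ is adapted. Let $\rho$ be an orthogonal representation of $G$ of even dimension, and let $c\in G$ be a complex conjugation. Then
\[m_\rho(E)\equiv\dim\rho^{c}+\theta(\rho)\pmod2.\]
\end{theorem}

\subsection{Set-up}

Both sides are additive in $\rho$. By considering $\rho\oplus\one\oplus\det\rho$, we reduce to two cases: $\rho=\one\oplus\epsilon$ with $\epsilon^2=1$, or $\det\rho=1$ and $\dim\rho\ge4$.

In both cases, there is a finite extension of $\Q_2(\zeta_3)$, with integers $\cO$, over which $\rho$ has a stable lattice $M$ with an invariant quadratic form $Q\colon M\to\cO$ whose polar form $(\ ,\ )$ is perfect. In the first case, take $M=\cO^2$ and $Q(x,y)=xy$, with $G$ permuting the coordinates through $\epsilon$. In the second case, use the fact that a finite subgroup of $\mathrm{SO}_{2r}(\overline\Q_2)$ is conjugate to a subgroup of $\mathrm{SO}_{2r}(\cO)$ for some $\cO$, where $\mathrm{SO}_{2r}$ is the split group scheme \cite[Prop.\ 8]{Ser96}.

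Let $\varpi$ be a uniformizer of $\cO$; dimensions below are taken over $\cO/\varpi$. Put $\bT=T\otimes M$, $\bV=\bT\otimes\Q_2$, $\bW=\bV/\bT$ and $\overline\bT=\bT/\varpi$. Let $\cF_v\subset H^1(\Q_v,\overline\bT)$ be the image of $H^1_f(\Q_v,\bT)$. It is its own annihilator under local duality, and the Selmer group $\Sel_\cF(\overline\bT)$ is the $\varpi$-torsion of the Bloch--Kato Selmer group $\Sel(\bW)$. The latter has $\cO$-corank $m_\rho(E)$.

Since the image of $G_\Q$ on $E[2]$ is cyclic of order $3$, there is a symplectic basis $e_1,e_2$ of $T\otimes\cO$ in which $G_\Q$ acts diagonally modulo $2$. Hence $\overline\bT=U\oplus U^\vee$, where $U=e_1\otimes M/\varpi$. Define a bilinear form on $\bT$ by
\[C(e_1\otimes m_1+e_2\otimes m_2,\ e_1\otimes m_1'+e_2\otimes m_2')=(m_1,m_2').\]
The perfect alternating pairing $\bT\times\bT\to\cO(1)$ is $\langle x,y\rangle=C(x,y)-C(y,x)$.

If $\sigma\in G_\Q$ has matrix $(a_{ij})$ on $T\otimes\cO$, then for $x=e_1\otimes m_1+e_2\otimes m_2$,
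\begin{equation}\label{eq:almost}
C(\sigma x,\sigma x)-\det(a_{ij})\,C(x,x)=2a_{11}a_{21}Q(m_1)+2a_{12}a_{21}(m_1,m_2)+2a_{12}a_{22}Q(m_2).
\end{equation}
This lies in $4\cO$, because $a_{12},a_{21}\in2\cO$.

\subsection{A local formula}

\begin{lemma}\label{lem:alternating}
We have $m_\rho(E)\equiv\dim\Sel_\cF(\overline\bT)\pmod2$.
\end{lemma}

\begin{proof}
Each generator $a$ of the inverse different of $\cO$ gives a perfect alternating pairing $\Tr(a\langle\ ,\ \rangle)$ on the $\Z_2$-lattice $\bT$. It induces a perfect Cassels--Tate pairing on the finite module $\Sel(\bW)/\Sel(\bW)_{\rm div}$. By \cite[Thm.\ 1.7 and Rem.\ 1.8]{MS1}, such a pairing is alternating if the form on $\bT/2$ has a Galois-invariant quadratic refinement. By \eqref{eq:almost}, $x\mapsto\Tr(aC(x,x))$ is such a refinement.

Fix one of these pairings, which is $\cO$-balanced by naturality. Multiplying $a$ by a unit $u$ shows that $ux$ pairs trivially with $x$, for all $x$. Units generate $\cO$ additively, so the associated $\cO$-bilinear pairing is alternating. The finite module therefore has an even number of cyclic factors.
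\end{proof}

Define a quadratic form on $H^1(\Q_v,\overline\bT)=H^1(\Q_v,U)\oplus H^1(\Q_v,U^\vee)$ by $q_v(x_1+x_2)=\inv_v(x_1\cup x_2)$. Its polar form is the local duality pairing. A \emph{Lagrangian} is a subspace of half dimension on which the quadratic form vanishes. Recall that Lagrangians fall into two families, and that $\Lambda$ and $\Lambda'$ lie in the same family if and only if $\dim\Lambda/(\Lambda\cap\Lambda')$ is even.

\begin{lemma}\label{lem:lagrangian}
Each $\cF_v$ is a Lagrangian.
\end{lemma}

\begin{proof}
Let $x$ be a cocycle representing a class in $H^1_f(\Q_v,\bT)$, and put $\kappa(\sigma)=C(x(\sigma),x(\sigma))\in\cO(1)$. Expanding $\kappa(\sigma\tau)$ and using \eqref{eq:almost}, we find that
\[(x\cup x-d\kappa)(\sigma,\tau)\equiv2C(x(\sigma),\sigma x(\tau))\pmod4.\]
So $y=\frac12(x\cup x-d\kappa)$ is a cocycle with values in $\cO(1)$, whose reduction has invariant $q_v(x\bmod\varpi)$. The class of $2y$ is that of $x\cup x$, which is zero. Since $H^2(\Q_v,\cO(1))$ is torsion-free, the class of $y$ is zero as well.
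\end{proof}

\begin{proposition}\label{prop:local}
We have $m_\rho(E)\equiv\sum_vt_v\pmod2$, where
\[t_v=\dim\bigl(\cF_v\cap H^1(\Q_v,U)\bigr)-\dim H^0(\Q_v,U).\]
\end{proposition}

\begin{proof}
Let $\mathcal G_v=\cF_v\cap H^1(\Q_v,U)$ and $\cF'_v=\mathcal G_v\oplus\mathcal G_v^\perp$. The Lagrangians $\cF_v$ and $\cF'_v$ have the same intersection with $H^1(\Q_v,U)$, so they lie in the same family. Let $\Sigma$ be a large finite set of places. By reciprocity and Poitou--Tate duality, the global classes unramified outside $\Sigma$ have Lagrangian image in $\bigoplus_{v\in\Sigma}H^1(\Q_v,\overline\bT)$. Hence
\[\dim\Sel_\cF(\overline\bT)\equiv\dim\Sel_{\cF'}(\overline\bT)=\dim\Sel_{\mathcal G}(U)+\dim\Sel_{\mathcal G^\perp}(U^\vee)\pmod2.\]
Neither $U$ nor $U^\vee$ has global invariants. So by the Greenberg--Wiles formula \cite[8.7.9]{NSW}, the difference of the last two dimensions is $\sum_vt_v$. Now apply Lemma \ref{lem:alternating}.
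\end{proof}

\subsection{The local terms}

For any $\cO$-lattice $\Lambda$ with a $G_{\Q_v}$-action, the cohomology sequence of multiplication by $\varpi$ gives
\begin{equation}\label{eq:ranks}
\dim H^1(\Q_v,\Lambda)/\varpi-\dim H^0(\Q_v,\Lambda/\varpi)=\rk_\cO H^1(\Q_v,\Lambda)-\rk_\cO H^0(\Q_v,\Lambda).
\end{equation}
Recall also that $H^0(\Q_p,\bV)=H^1(\Q_p,\bV)=0$ for odd $p$.

\begin{lemma}\label{lem:cd}
In cases \textup{(c)} and \textup{(d)}, the number $t_p$ is even.
\end{lemma}

\begin{proof}
In case (c), the eigenlines of Frobenius on $T\otimes\cO$ give a decomposition of $\bT$ that lifts $U\oplus U^\vee$. So $t_p=0$ by \eqref{eq:ranks}.

In case (d), inertia acts trivially on $M$, and acts on $T$ through a finite subgroup of $\mathrm{SL}_2(\Z_2)$. If it acts non-trivially on $E[2]$, then all local cohomology of $\overline\bT$ vanishes. Otherwise it acts on $T$ through $\{\pm1\}$, and $\overline\bT$ is unramified. The unramified classes form a Lagrangian $H^1_{\rm ur}$, which meets $H^1(\Q_p,U)$ in a space of dimension $\dim H^0(\Q_p,U)$. Hence
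\[t_p\equiv\dim\cF_p/(\cF_p\cap H^1_{\rm ur})\pmod2.\]
If inertia acts trivially on $T$, this is $0$. If not, restriction to inertia identifies $H^1(\Q_p,\bT)$ with $(\bT/2)^{\mathrm{Frob}_p}$, and the right side is the dimension of the image of this module in $\overline\bT$. That dimension is the number of zero elementary divisors of $\mathrm{Frob}_p-1$ over $\cO/2$. It is even, because $\bT/2$ is the sum of two mutually dual free $\cO/2$-modules that are stable under Frobenius.
\end{proof}

\begin{lemma}\label{lem:ab}
Modulo $2$, we have $t_p\equiv\dim\Hom_{G_{\Q_p}}(\epsilon_p,\rho)$ in case \textup{(a)}, $t_2\equiv0$ in case \textup{(b)}, and $t_\infty\equiv\dim\rho^c$.
\end{lemma}

\begin{proof}
In each case, there is an exact sequence $0\to T^+\to T\to T^-\to0$ of $G_{\Q_v}$-lattices with $T^\pm$ of rank one. We have $T^-=\Z_2(\epsilon_p)$ in case (a), and $T^-=T_2\widetilde E$ in case (b). At $\infty$, complex conjugation is trivial on $E[2]$, so $T$ is the sum of its eigenlines, and we let $T^+$ be the fixed one. Define $\bT^\pm$, $\bV^\pm$, $\bW^\pm$ and $\overline\bT{}^\pm$ as before.

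The group $G_{\Q_v}$ preserves a line in $E[2]$, so it acts trivially on $E[2]$. Thus $H^1(\Q_v,\overline\bT)=e_1\mathcal H\oplus e_2\mathcal H$, where $\mathcal H=H^1(\Q_v,M/\varpi)$. The duality pairing on $\mathcal H$ is alternating, since $x\cup x=d(Q\circ x)$ for any cocycle $x$. It follows that $\dim\mathcal H$ is even, and that $\ell\otimes\mathcal H$ is a Lagrangian for every line $\ell\subset T\otimes\cO/\varpi$. Any two of these are equal or transverse, so they lie in one family. We may therefore replace $U$ by $\overline\bT{}^+$ when computing $t_v$ modulo $2$.

We claim that $\cF_v\cap H^1(\Q_v,\overline\bT{}^+)$ is the image of $H^1(\Q_v,\bT^+)$. At $\infty$, this follows from the splitting of $T$. For finite $v$, the space $H^1_f(\Q_v,\bV)$ is the image of $H^1(\Q_v,\bV^+)$. Indeed, both are zero for odd $v$, and for $v=2$ this follows from \cite[\S2]{Gre}, applied over a completion of $L$. So a class in $H^1(\Q_v,\overline\bT{}^+)$ lies in $\cF_v$ if and only if its image in $H^1(\Q_v,\bW^+)$ lies in
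\[H^1(\Q_v,\bW^+)_{\rm div}+\partial H^0(\Q_v,\bW^-),\]
where $\partial$ is the connecting map.

Now $H^0(\Q_v,\bW^-)$ is the sum of a divisible group and a group killed by $2^n$. In case (a), this is because $G_{\Q_v}$ acts on $\bT^-$ through a group of order dividing $2|G|$. In case (b), it follows from the last condition in the definition. The map $\partial$ kills $2^n$-torsion, since our exact sequence splits modulo $2^n$. So the displayed group is $H^1(\Q_v,\bW^+)_{\rm div}$, whose preimage in $H^1(\Q_v,\overline\bT{}^+)$ is the image of $H^1(\Q_v,\bT^+)$. This proves the claim.

By \eqref{eq:ranks}, we get $t_v\equiv\rk H^1(\Q_v,\bT^+)-\rk H^0(\Q_v,\bT^+)$. At $\infty$, this is $-\dim\rho^c$. At finite $v$, the local Euler characteristic formula and local duality show that it is congruent to $\rk H^0(\Q_v,\bT^-)$, since $\dim\rho$ is even. This rank is $\dim\Hom_{G_{\Q_p}}(\epsilon_p,\rho)$ in case (a), and $0$ in case (b).
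\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parity}]
Combine Proposition \ref{prop:local} with Lemmas \ref{lem:cd} and \ref{lem:ab}.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

We first construct adapted curves, and then the measure to which we apply Theorem \ref{thm:shrink}.

\begin{lemma}\label{lem:curves}
For any sign datum, there are adapted curves without complex multiplication, with infinitely many distinct $j$-invariants.
\end{lemma}

\begin{proof}
Let $S_0$ consist of $P$, the prime $2$, the primes ramified in $L$, and one further prime $p_0$ that splits completely in $L$. Fix a large $n$. For each $p\in S_0$, we choose a curve over $\Q_p$ whose discriminant is a square.
\begin{itemize}
\item If $p\in P$, take the twist by $\epsilon_p$ of the Tate curve with parameter $p^{2^n}$. It satisfies (a).
\item If $p=2\notin P$, take the curve of conductor $49$ and discriminant $-7^3$. It has complex multiplication by $\Z[\frac{1+\sqrt{-7}}2]\subset\Q_2$, so its Tate module splits over $\Q_2$. It satisfies (b) for all large $n$.
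\item For the remaining $p$, take $y^2=g(x)$, where $g$ is a monic cubic that is irreducible modulo $p$. It satisfies (c).
\end{itemize}
These conditions are open in the Weierstrass coefficients, so we may assume that the $j$-invariants $j_p$ are not $0$ or $1728$. The identity $c_6^2=(j-1728)\cdot\mathrm{disc}$ shows that $j_p=1728+u_p^2$ with $u_p\in\Q_p$.

By strong approximation, there are infinitely many $u\in\Q$ that are integral outside $S_0$ and as close as we like to each $u_p$. For $j=1728+u^2$, a suitable quadratic twist $E$ of
\[y^2+xy=x^3-\frac{36}{j-1728}x-\frac1{j-1728}\]
is close to the chosen curve at each $p\in S_0$. It satisfies (d) at all other primes, since $j$ is integral there. Its discriminant is a square, and Frobenius at $p_0$ lies in $G_L$ and has order $3$ on $E[2]$. So $\Q(E[2])$ is a cyclic cubic field not contained in $L$. Finally, we discard the finitely many CM $j$-invariants.
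\end{proof}

We use the following theorem of Bump, Friedberg and Hoffstein \cite{BFH}, which applies to every $E/\Q$ by modularity. Given a finite set of primes containing the bad primes of $E$, there are quadratic fields $\Q(\sqrt{d_0})$ and $\Q(\sqrt{d_1})$ in which they all split, such that $L(E_{d_i},s)$ vanishes to order exactly $i$ at $s=1$. Here $d_0$ has the same sign as $w(E)$.

\begin{proposition}\label{prop:heegner}
Suppose that $L(E,s)$ has a simple zero at $s=1$. If $S$ is large enough, then there is a measure $h$ for $\cX_\Q$ such that $h(0)\ne0$, and $\rk E^\chi(\Q)\ge1$ whenever $h(\chi)\ne0$.
\end{proposition}

\begin{proof}
Choose an imaginary quadratic field $F=\Q(\sqrt{d_0})$ in which $2$, $3$ and all bad primes split, with $L(E_{d_0},1)\ne0$. We assume that $S$ contains the primes ramified in $F$. For a squarefree product $m$ of silent primes, let $y_m\in E(F[m])$ be the Heegner point over the ring class field of conductor $m$. For a silent prime $p\nmid m$, we have
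\[\Tr_{F[mp]/F[m]}y_{mp}=\begin{cases}a_py_m&\text{if $p$ is inert in $F$},\\(a_p-\sigma_{\mathfrak p}-\sigma_{\mathfrak p}^{-1})y_m&\text{if }p=\mathfrak p\bar{\mathfrak p},\end{cases}\]
where $\sigma_{\mathfrak p}$ is the Frobenius element \cite[Prop.\ 3.10]{Dar}.

Let $\Q_m$ be the compositum of the quadratic fields attached to the characters in $\cX_\Q$ of conductor dividing $m$. By genus theory, $\Q_m\subset F[m]$. Put $Q_m=\Tr_{F[m]/\Q_m}y_m$. Then $\Tr_{\Q_{mp}/\Q_m}Q_{mp}=u_pQ_m$, where $u_p$ is either $a_p$ or $a_p-2\sigma_p$, and $\sigma_p\in\Hom(\cX_\Q,\F_2)$ is a fixed lift of Frobenius at $p$. Since $p$ is silent, $a_p$ is odd, so $u_p$ is a unit in the ring of measures. The points
\[Q'_m=\Bigl(\prod_{p\mid m}u_p^{-1}\Bigr)Q_m\in E(\Q_m)\otimes\Z_2\]
are therefore compatible under traces.

The prime $2$ splits completely in each of the fields $\Q_m$. Fix an embedding of their union into the field of $2$-adic numbers, and a continuous homomorphism $\log$ from the $2$-adic points of $E$ to $\Z_2$ with finite kernel. Let
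\[h=\varprojlim_m\sum_{\delta\in\Gal(\Q_m/\Q)}\log(\delta Q'_m)\,\delta.\]
If $h(\chi)\ne0$, then the $\chi$-eigenspace of some $E(\Q_m)\otimes\Q$ is non-zero, so $\rk E^\chi(\Q)\ge1$. By the Gross--Zagier formula \cite{GZ}, the point $\Tr_{F[1]/F}y_1$ has infinite order. Since $w(E)=-1$, it is fixed by complex conjugation up to torsion \cite[Prop.\ 3.11]{Dar}. So $Q_1$ has infinite order, and $h(0)=\log Q_1\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Enlarge the sign datum by one new prime, unramified in $L$ and with Frobenius conjugate to $c$, equipped with the trivial character. We continue to write $\theta$ for the function attached to the original datum. Let $E$ be a curve from Lemma \ref{lem:curves}, adapted to the enlarged datum. Every twist of $E$ that is locally trivial at $S_0$ is also adapted.

Let $E'$ be such a twist, and let $\rho$ be orthogonal. The new prime contributes $\dim\rho^c$, so Theorem \ref{thm:parity} gives $m_\rho(E')\equiv\theta(\rho)$ when $\dim\rho$ is even. When $\dim\rho$ is odd, we apply it to $\rho\oplus\one$. Since $\theta(\one)$ is odd, we conclude that
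\begin{equation}\label{eq:parity}
m_\one(E')=1\quad\Longrightarrow\quad m_\rho(E')\equiv\theta(\rho)\pmod2\ \text{ for all orthogonal }\rho.
\end{equation}

By \cite{BFH}, we may assume that $L(E,s)$ has a simple zero at $s=1$. Take $S\supset S_0$ and $h$ as in Proposition \ref{prop:heegner}, and apply Theorem \ref{thm:shrink}. After replacing $E$ by the resulting twist, enlarging $S$, and translating and restricting $h$, we have $h(0)\ne0$ and $(\bigwedge^2X(E/L))^G=0$.

The representation $X(E/L)$ is self-dual \cite[Thm.\ 1.1]{DD09}. A symplectic constituent, a repeated orthogonal constituent, or a pair of distinct dual constituents would each give a non-zero invariant in its exterior square. So $X(E/L)\otimes\overline\Q_2$ is a sum of distinct irreducible orthogonal representations. It contains $\one$, because $h(0)\neq0$. By \eqref{eq:parity}, it is the representation in part (2) of the theorem.

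It remains to count twists. Let $\mathcal P$ be the set of silent primes that split completely in $L$, which has density $\alpha$. Let $\cX'\subset\cX_\Q$ be the group of characters ramified only in $\mathcal P$. These restrict to elements of $\cX_L$. Apply Lemma \ref{lem:semi} with $N=T$, once over $L$ and once with $\Q$ in place of $L$. Together with a congruence on $h(\chi)-h(0)$, this gives a set $U\subset\cX'$ as in Lemma \ref{lem:dense}, such that every $\chi\in U$ satisfies
\[h(\chi)\ne0,\qquad\dim X(E^\chi/\Q)\le1,\qquad\dim X(E^\chi/L)\le\dim X(E/L).\]
The first two conditions give $\rk E^\chi(\Q)=m_\one(E^\chi)=1$. By \eqref{eq:parity}, every constituent of $X(E/L)$ occurs in $X(E^\chi/L)$. By the third condition, these two representations are isomorphic.

The group $\cX'$ has finite index in the subgroup of $\Q^\times/\Q^{\times2}$ generated by $\mathcal P$. By Lemma \ref{lem:dense}, finitely many translates of $U$ cover this subgroup. There are $\gg H/(\log H)^{1-\alpha}$ squarefree products of primes in $\mathcal P$ up to $H$ \cite[\S2]{Ser76}. Multiplication by a fixed square class changes the squarefree representative by a bounded factor, so the same lower bound holds for the squarefree integers $d\le H$ in $U$.

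Finally, discard the $O(H/\log H)$ values of $d$ with fewer than two prime factors. If $p\mid d$, then inertia above $p$ in $G_L$ contains an element acting as $-1$ on $E_d[\ell]$ for all primes $\ell\ne p$. So for the remaining $d$, the group $E_d(L)$ has no odd torsion. It has no $2$-torsion, since $E(L)[2]=0$.
\end{proof}

\section{Application to rank stability and Hilbert's tenth problem}\label{sec:applications}

Let $K$ be a number field with Galois closure $L$, and let $G_0=\Gal(L/K)$. An irreducible representation $\rho$ occurs in $\Ind_K^\Q\one$ if and only if $\rho^{G_0}\ne0$.

\begin{lemma}\label{lem:criterion}
Suppose that there is a sign datum such that $\theta(\one)$ is odd, and $\theta(\rho)$ is even for every non-trivial irreducible orthogonal $\rho$ with $\rho^{G_0}\ne0$. Then the conclusion of Theorem \ref{thm:main} holds for $K$.
\end{lemma}

\begin{proof}
Let $E$ be one of the twists produced by Theorem \ref{thm:general}. Then $X(E/K)=X(E/L)^{G_0}$ has dimension one, and $\rk E(\Q)=1$. So $\rk E(K)=1$, and the $2$-primary part of the Tate--Shafarevich group of $E/K$ is finite. If $x\in E(K)$, then a non-zero multiple of $x$ lies in $E(\Q)$, so $gx-x$ is torsion for all $g\in G$. Since $E(L)$ is torsion-free, $E(K)=E(\Q)\simeq\Z$.
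\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p$ have exactly one prime of $K$ above it, and let $D_p\subset G$ be a decomposition group. Take $P=\{p\}$ and $\epsilon_p=1$, so that $\theta(\rho)=\dim\rho^{D_p}$. By Mackey's formula,
\[\sum_{\rho\text{ irreducible}}\dim\rho^{G_0}\cdot\dim\rho^{D_p}=\#(D_p\backslash G/G_0)=1.\]
The trivial representation contributes $1$. So $\theta(\rho)=0$ for every other irreducible $\rho$ with $\rho^{G_0}\ne0$, and Lemma \ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:root}]
Let $P$ be the set of bad primes of $E_0$. For $p\in P$, let $\epsilon_p$ be the unramified character by which $E_0/\Q_p$ is a twist of a Tate curve. Let $\rho$ be orthogonal. By \cite[Thm.\ 2]{Roh}, the local root number of $E_0$ twisted by $\rho$ is $(-1)^{\dim\rho}$ at $\infty$. It is $(\det\rho)_p(-1)$ at a good prime, and $(\det\rho)_p(-1)\cdot(-1)^{\dim\Hom(\epsilon_p,\rho)}$ at $p\in P$. By the product formula for $\det\rho$,
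\[w(E_0,\rho)=(-1)^{\dim\rho^c+\theta(\rho)}.\]
Add to $P$ a new prime, unramified in $L$ and with Frobenius conjugate to $c$, equipped with the trivial character. The new datum satisfies $w(E_0,\rho)=(-1)^{\theta(\rho)}$, so Lemma \ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:h10}]
Theorems \ref{thm:main} and \ref{thm:root} give a curve $E/\Q$ with $0<\rk E(\Q)=\rk E(K)$. Now apply \cite[Thm.\ 1.1]{PV}.
\end{proof}

\end{document}
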